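\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\nf}[1]{\mathrel{\downarrow_{#1}}}
\newcommand{\ba}{\bar a}
\newcommand{\bb}{\bar b}
\newcommand{\by}{\bar y}
\newcommand{\bz}{\bar z}
\newcommand{\Z}{\mathbb{Z}}

\title[Amalgamation and tameness from categoricity]{Amalgamation, tameness, and independence from categoricity}
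\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Most of the stability theory of abstract elementary classes (AECs) assumes amalgamation and tameness. We show in ZFC that both follow from categoricity. This proves the eventual forms of two conjectures, one due to Grossberg and one to Grossberg and VanDieren.

\begin{thm}[Amalgamation and tameness from categoricity]\label{abstract-1}
For every cardinal $\lambda$ there is a cardinal $\mu$ with the following property. If $K$ is an AEC with $\LS(K) \le \lambda$ which is categorical in some cardinal $\ge \mu$, then $K_{\ge \mu}$ has amalgamation and is $\mu$-tame.
\end{thm}

The proof also describes the large models and the embeddings between them.

\begin{thm}[Independence from categoricity]\label{abstract-2}
Under the same hypotheses, $K_{\ge\mu}$ carries an independence relation on models which behaves like nonforking in a superstable theory. Moreover, an extension of a model $M \in K_{\ge \mu}$ is determined over $M$ by a single cardinal invariant.
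\end{thm}

Type shortness cannot be added to the list. If there is no measurable cardinal, then some totally categorical fully good AEC is not short. Thus ZFC does not prove a positive answer to a question of Vasey.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{vasey-indep}, Vasey builds a global independence relation in a categorical AEC. He assumes that the class has amalgamation and that its Galois types satisfy several locality conditions: full tameness, shortness, and dense type-locality. Hypotheses of this kind take the place of the compactness theorem in a large part of the literature. It has long been expected that the two most important ones are automatic in categorical classes. We state the conjectures in eventual form, in which ``high-enough'' depends only on the L\"owenheim-Skolem-Tarski number.

\begin{conjecture}[Grossberg \cite{grossberg}]\label{conj-ap}
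An AEC categorical in a high-enough cardinal has amalgamation in all high-enough cardinals.
\end{conjecture}

\begin{conjecture}[Grossberg and VanDieren \cite{gv}]\label{conj-tame}
An AEC categorical in a high-enough cardinal is tame.
\end{conjecture}

The earlier results toward these conjectures use additional axioms. Makkai and Shelah \cite{makkai-shelah} derived amalgamation from categoricity using a strongly compact cardinal, and Boney \cite{boney} showed that a strongly compact cardinal above $\LS(K)$ makes $K$ tame. With such a cardinal, Shelah and Vasey \cite{shelah-vasey} proved that categorical classes are eventually excellent. Without large cardinals, the basic tool is Shelah's theorem \cite[I.3.8]{shelah-book} that categoricity in $\lambda$ and $\lambda^+$ gives amalgamation in $\lambda$, provided that $2^\lambda < 2^{\lambda^+}$. Shelah also showed that amalgamation and categoricity give tameness over saturated models \cite{sh394}.

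Shelah's eventual categoricity conjecture was recently proved in ZFC \cite{openai}.\footnote{Esp\'indola \cite{espindola} had earlier announced a proof, along with related results, by topos-theoretic methods. We do not use that work.} Combined with the results just quoted, this settles both conjectures when $2^\lambda < 2^{\lambda^+}$ for all $\lambda$. In ZFC the same argument gives amalgamation only in \emph{unboundedly many} cardinals. The difficulty is to fill the gaps between them, since there is no general way to move amalgamation from one cardinal to another.

Here we prove both conjectures in ZFC. We obtain more (Theorem \ref{main-thm}). The large models carry a pregeometry, and extensions of a model are classified by their dimension, as in the theorem of Baldwin and Lachlan \cite{bl}. Independent cubes of one-dimensional extensions can be completed, in exactly one way, in every finite dimension. Finally, there is an independence relation on models with existence, uniqueness, symmetry, and the local character of a superstable theory. This is the part of the conclusion of \cite[Theorem 15.1]{vasey-indep} that concerns models, with categoricity as the only hypothesis.

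The idea is to express amalgamation as the \emph{categoricity of another AEC}, and then to transfer that categoricity. Consider the class of spans $N \ge M \le N'$ in which $N$ and $N'$ come with bases over $M$ that are indexed by the elements of $M$. If this class is categorical in $\lambda$, then each such span is isomorphic to one with $N = N'$, and amalgamation in $\lambda$ follows. We construct a pregeometry which makes this class an AEC, and we prove its categoricity at suitable cardinals of countable cofinality. For cubes of higher dimension, we alternate this argument with an application of a weak diamond principle that holds in ZFC.

Several of the tools are adapted from earlier work. Types that stabilize as the cardinal grows, isolation at closure points of countable cofinality, the pregeometry of a minimal type, and the lifting of maps between boundaries of finite systems all occur in the proof of the main theorem of \cite{openai}. That theorem concerns the categoricity spectrum, and we use only its statement; the versions of these tools that we need are proved below. Lemma \ref{locality} is a form of Shelah's weak tameness argument \cite{sh394}. Cubes of models go back to \cite{sh87b}, and the use of weak diamond in Lemma \ref{wd-cubes} follows the pattern of \cite{sh87b, shelah-vasey}.

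Two limitations should be stated. First, Theorems \ref{abstract-1} and \ref{abstract-2} depend on the main theorem of \cite{openai} (Fact \ref{ecc}), which is at present a preprint. We apply it to auxiliary classes, so it is needed even when $K$ is assumed to be categorical on a tail. Second, we do not compute $\mu$. The original conjectures propose explicit bounds, and we do not prove those bounds.

The paper is organized as follows. Section \ref{prelim-sec} lists the results we quote. Section \ref{types-sec} defines types in the absence of amalgamation, and Section \ref{primes-sec} builds prime models at closure points. Section \ref{geom-sec} constructs the pregeometry. Section \ref{cubes-sec} contains the transfer to all large cardinals. The main theorems are derived in Section \ref{main-sec}, and Section \ref{example-sec} gives the counterexample to shortness.

\section{Preliminaries}\label{prelim-sec}

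We assume familiarity with AECs and Galois types \cite{baldwin}. We write $\le$ for the strong substructure relation, and ``embedding'' always means $K$-embedding. Categoricity in $\lambda$ includes the existence of a model of size $\lambda$. Sets and models are treated as tuples when convenient. A statement about \emph{large} cardinals, or large models, is asserted above some threshold.

\begin{fact}[\cite{openai}]\label{ecc}
For every $\lambda$ there is $\mu$ such that an AEC $K$ with $\LS(K) \le \lambda$ which is categorical in some cardinal $\ge \mu$ is categorical in every cardinal $\ge \mu$. In particular, an AEC categorical in unboundedly many cardinals is categorical in all large cardinals.
\end{fact}

\begin{fact}[Ehrenfeucht-Mostowski models, see \cite{baldwin}]\label{em}
An AEC $K$ with arbitrarily large models has a \emph{blueprint}: a functor $E$ from linear orders to $K$, taking inclusions to strong inclusions, with $\|E(I)\| = |I| + \LS(K)$. Each element of $E(I)$ is the value of one of $\LS(K)$ many terms at a finite increasing tuple from $I$, and order embeddings act by substitution.
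\end{fact}

\begin{remark}\label{shift}
Suppose that $I$ has no last element and $x = \tau(\by, \bz) \in E(I + J) \setminus E(I)$, with $\by$ in $I$ and $\bz$ in $J$. Then $\tau(\by, \bz) \neq \tau(\by, \bz')$ whenever $\bz < \bz'$: otherwise, by indiscernibility, $x$ would also be the value of $\tau$ at a tuple from $I$. It follows that $x \notin E(I')$ for any order $I'$ which contains $\by$ and lies below $\bz$.
\end{remark}

We will need $\chi^+$-saturated dense linear orders without endpoints. They exist in every size $\nu \ge 2^\chi$: take the sum, indexed by $\nu + 1$, of copies of one of size $2^\chi$.

\begin{fact}[Devlin and Shelah]\label{wd}
Let $\theta$ be infinite and let $\rho$ be least with $2^\rho > 2^\theta$. Let $\seq{A_s : s \in {}^{\le \rho}2}$ be a tree of sets, increasing and continuous along branches, with $|A_s| < \rho$ for $s \in {}^{<\rho}2$. Let $F_\eta : A_\eta \to \rho$ be given for $\eta \in {}^\rho 2$. Then there are $s$, $\eta \supseteq s0$, and $\eta' \supseteq s1$ such that $F_\eta$ and $F_{\eta'}$ agree on $A_s$.
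\end{fact}
\begin{proof}
The cardinal $\rho$ is regular and $2^{<\rho} = 2^\theta < 2^\rho$, so the weak diamond holds at $\rho$ (\cite{devlin-shelah}, \cite[Appendix, \S 1]{pif}). We may assume each $A_s$ is an ordinal. For $s \in {}^\delta 2$ and $F : \delta \to \delta$, let $c(s, F) = 1$ if $A_s \subseteq \delta$ and $F$ agrees on $A_s$ with $F_\eta$ for some $\eta \supseteq s0$. Let $c(s,F) = 0$ otherwise. Let $\eta'$ be a weak diamond sequence for $c$. There is $\delta$, closed under $F_{\eta'}$, such that $s := \eta' \rest \delta$ has $A_s \subseteq \delta$ and $c(s, F_{\eta'} \rest \delta) = \eta'(\delta)$. This value cannot be $0$, and the conclusion follows.
\end{proof}

A Galois type over a model of size $\nu$ is \emph{minimal} if it is nonalgebraic and has at most one nonalgebraic extension to each larger model of size $\nu$.

\begin{fact}\label{stable-facts}
Let $\nu \ge \LS(K)$. Suppose $K_\nu$ is nonempty, has amalgamation and no maximal models, and is stable.
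\begin{enumerate}
\item \cite[II.1.14]{shelah-book} There is $M \in K_{\nu^+}$ such that whenever $M_0 \le M$ and $M_0 \le M_1$, with $M_0, M_1 \in K_\nu$, the model $M_1$ embeds into $M$ over $M_0$.
\item (Shelah, see \cite{sh394, baldwin}) Some model in $K_\nu$ has a minimal type.
\end{enumerate}
\end{fact}

\section{Types without amalgamation}\label{types-sec}

\begin{hypothesis}
Until the end of Section \ref{cubes-sec}, $K$ is an AEC categorical in every cardinal $\ge \lambda_0$, where $\lambda_0 > \LS(K)$, and $E$ is a blueprint for $K$.
\end{hypothesis}

Every model of size at least $\lambda_0$ is isomorphic to $E(I)$ for each order $I$ of its size. In particular it has arbitrarily large extensions. We call $\nu \ge \lambda_0$ an \emph{amalgamation cardinal} if $K_\nu$ has amalgamation.

\begin{lem}\label{ap-often}
There are unboundedly many amalgamation cardinals. If $\nu$ is one, then $K_\nu$ is stable and every $M \in K_{>\nu}$ has the property in Fact \ref{stable-facts}(1).
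\end{lem}
\begin{proof}
Let $\theta \ge \lambda_0$, let $\rho$ be as in Fact \ref{wd}, and suppose $[\theta, \rho)$ contains no amalgamation cardinal. By categoricity we can build a continuous tree of models $M_s$ of size $\theta + |s|$ such that $M_{s0}$ and $M_{s1}$ never amalgamate over $M_s$. The models $M_\eta$, $\eta \in {}^\rho 2$, are all isomorphic. This contradicts Fact \ref{wd}.

Let $\nu$ be an amalgamation cardinal. Since $\nu^+$ is well ordered, $E(\nu^+)$ realizes at most $\nu$ types over each submodel of size $\nu$. Any $\nu^+$ types over a model of size $\nu$ are realized in a model of size $\nu^+$, so $K_\nu$ is stable. The last assertion follows from categoricity in $\nu^+$.
\end{proof}

Let $\nu$ be an amalgamation cardinal, and let $x$, $y$ be tuples of length at most $\nu$ in $M, N \in K_{\ge \nu}$ respectively. We write $x \equiv_\nu y$ if strong submodels of size $\nu$ containing $x$ and $y$ have embeddings into a common model that identify $x$ with $y$. This is an equivalence relation, and it does not depend on the choice of submodels. By Lemma \ref{ap-often} it has the \emph{extension property}: if $x \equiv_\nu y$, $\|N\| > \nu$, and $x$ lies in $M_0 \le M$ with $\|M_0\| = \nu$, then some embedding $M_0 \to N$ sends $x$ to $y$.

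A tuple in the value of a blueprint is described by a sequence of terms and the order on the indices used. Tuples with the same description are $\equiv_\nu$-equivalent, because linear orders can be amalgamated.

\begin{lem}\label{stabilize}
For every infinite $\theta$ there is an amalgamation cardinal $t(\theta) \ge \theta$ such that, for all amalgamation cardinals $\nu \ge t(\theta)$, the relations $\equiv_\nu$ and $\equiv_{t(\theta)}$ agree on tuples of length at most $\theta$ in models of size at least $\nu$.
\end{lem}
\begin{proof}
Each $\equiv_\nu$ induces an equivalence relation on the set of descriptions of such tuples, and is determined by it, by categoricity. These relations become finer as $\nu$ grows, so they are eventually constant.
\end{proof}

We take $t$ nondecreasing. For tuples of length at most $\theta$ in models of size at least $t(\theta)$, we write $x \equiv y$ for $x \equiv_{t(\theta)} y$, and say that $x$ and $y$ have the same \emph{type}. We write $x \equiv_D y$ for $xD \equiv yD$. The type of a tuple in the value of a blueprint at $I$ is computed in its value at a large order extending $I$.

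Let $\kappa$ be a limit cardinal closed under $t$, and call a set \emph{small} if it has size less than $\kappa$. In models of size at least $\kappa$, all small tuples have types. The extension property now says that if $x \equiv y$ and $x'$ is small, then $xx' \equiv yy'$ for some $y'$. If $\kappa$ has cofinality $\omega$, a back and forth argument of length $\omega$ shows that a type-preserving map between small subsets of models of size $\kappa$ extends to an isomorphism.

\begin{remark}\label{counting}
Let $\theta \ge \LS(K)$, $\mu = \mu^\theta$, and $\|N\| \ge t(\mu)$. Then $N$ realizes at most $\mu$ types of length $\theta$ over any set of size $\mu$. To see this, write $N$ as $E$ of an ordinal and count descriptions.
\end{remark}

\section{Prime models at closure points}\label{primes-sec}

We will need prime models over several kinds of diagrams, so we isolate what the construction uses.

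\begin{defin}\label{scheme-def}
Consider a blueprint $I \mapsto N_I \in K$, possibly with more than $\LS(K)$ terms. Suppose it also names finitely many strong submodels and finitely many points of $N_I$, functorially in $I$. Write $\partial_I$ for this data, viewed as a tuple. We require that $\partial_I$ be the union of the $\partial_Y$ for finite $Y \subseteq I$, and that it have size $|I|$ when $I$ is large. A \emph{copy} of $\partial_I$ in $N \in K$ consists of embeddings of the named submodels into $N$ and images for the named points.

A \emph{scheme} is such a blueprint together with a class of copies, called \emph{admissible}, satisfying:
\begin{enumerate}
\item[(a)] The inclusion of $\partial_I$ in $N_I$ is admissible. Admissibility passes to suborders. If $f$ is an embedding, then $h$ is admissible if and only if $f \circ h$ is.
\item[(b)] For unboundedly many amalgamation cardinals $\nu$, any two admissible copies of a $\partial_I$ with $|I| = \nu$ are $\equiv_\nu$-equivalent. We call such $\nu$ \emph{suitable}.
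\item[(c)] If $I$ has suitable size and is the union of a chain of suborders, then a copy of $\partial_I$ that is admissible on each of them is admissible.
\item[(d)] If $I$ and $I'$ have the same large size, then there is a componentwise isomorphism $\partial_I \cong \partial_{I'}$ which preserves admissibility of copies.
\end{enumerate}
We discard the suitable cardinals below the threshold in (d).
\end{defin}

\begin{example}\label{trivial-scheme}
The \emph{trivial scheme} has $N_I = \partial_I = E(I)$, and all its copies are admissible. Every amalgamation cardinal is suitable for it.
\end{example}

Fix a scheme. We usually identify $\partial_I$ with the copy under discussion.

A \emph{$\theta$-pattern} consists of orders $Y, Y'$ of size at most $\theta$ and two sequences of at most $\theta$ terms with indices in $Y + Y'$. For each order $I \supseteq Y$ it determines two tuples $x, x'$ in $N_{I + Y'}$. We say that $I$ \emph{separates} the pattern if $x \not\equiv_{\partial_I} x'$. There is only a set of $\theta$-patterns up to isomorphism. Hence there is a cardinal $g(\theta)$, at least $\theta$ and at least the number of terms, such that every $\theta$-pattern that is separated by some order is separated by one of size at most $g(\theta)$. We record this as follows.

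\begin{remark}\label{pattern}
Suppose that every extension of $Y$ of size at most $g(\theta)$ embeds into $I$ over $Y$. If $x \equiv_D x'$ for all $D \subseteq \partial_I$ of size at most $g(\theta)$, then no order separates the pattern.
\end{remark}

\begin{lem}\label{locality}
Let $\nu \ge 2^{g(\theta)} + t(g(\theta))$ be suitable, and let $N$ contain an admissible copy of $\partial_I$, where $|I| = \nu$. Let $x, x'$ be tuples of length at most $\theta$ in $N$. If $x \equiv_D x'$ for all $D \subseteq \partial_I$ of size at most $g(\theta)$, then $x \partial_I \equiv_\nu x' \partial_I$.
\end{lem}
\begin{proof}
By (d), we may assume that $I$ is $g(\theta)^+$-saturated. By (b) and the extension property, we may move $xx'$ over $\partial_I$ into $N_{I + J}$, for a large $J$. There $x$ and $x'$ are given by a pattern. By Remark \ref{pattern}, $I$ does not separate it.
\end{proof}

A \emph{closure point} of the scheme is a strong limit cardinal $\kappa$ of cofinality $\omega$ which is closed under $t$ and $g$ and is a limit of suitable cardinals. These are the members of cofinality $\omega$ of a closed unbounded class.

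Let $\kappa$ be a closure point, and let $N$ contain an admissible copy of $\partial_I$, where $|I| = \kappa$. A small tuple $x$ in $N$ is \emph{isolated by} a small set $D \subseteq \partial_I$ if every $x'$ in $N$ with $x' \equiv_D x$ has the same type as $x$ over all small subsets of $\partial_I$. By the extension property, subtuples of isolated tuples are isolated.

\begin{lem}\label{density}
For every small $x$ in $N$ and small $D \subseteq \partial_I$, there is an isolated $x'$ in $N$ with $x' \equiv_D x$.
\end{lem}
\begin{proof}
Suppose not. Let $\theta < \kappa$ bound $\LS(K)$, $|D|$, and the length of $x$. Put $\mu := 2^{g(\theta)}$ and let $\chi$ be least with $2^\chi > \mu$. Let $\nu \in [t(\mu), \kappa)$ be suitable. For $s \in {}^{\le \chi} 2$ we build:
\begin{enumerate}
\item Suborders $I_s \subseteq I$ of size $\nu$, increasing and continuous along branches, with $D \subseteq \partial_{I_\emptyset}$.
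\item Models $N_s \le N$ of size $\nu$ containing $\partial_{I_s}$, and tuples $x_s$ in $N_s$, with $x_\emptyset = x$.
\item Commuting embeddings $N_s \to N_{s'}$, for $s \subseteq s'$, which fix $\partial_{I_s}$ and send $x_s$ to $x_{s'}$.
\item For $s$ of length less than $\chi$, a set $D_s \subseteq \partial_{I_{s0}} = \partial_{I_{s1}}$ of size at most $g(\theta)$ with $x_{s0} \not\equiv_{D_s} x_{s1}$.
\end{enumerate}

\emph{This is enough.} The $2^\chi$ tuples $x_\eta$, $\eta \in {}^\chi 2$, have distinct types over $\bigcup_s D_s$. This set has size at most $\mu$, contradicting Remark \ref{counting}.

\emph{This is possible.} At a successor step, $x_s \equiv_D x$, so $x_s$ is not isolated. Thus some $x'$ has the same type as $x_s$ over $\partial_{I_s}$, but not over some larger small set. Apply Lemma \ref{locality} to a suborder of a large enough suitable size below $\kappa$. We find that $x_s$ and $x'$ already differ over a set $D_s$ of size at most $g(\theta)$. Put $x_{s0} := x_s$ and $x_{s1} := x'$. The extension property gives the required embeddings.

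At a limit step, take the direct limit of the earlier models. It has size $\nu$ and contains a copy of $\partial_{I_s}$, which is admissible by (a) and (c). By (b) and the extension property, the direct limit embeds into $N$ over $\partial_{I_s}$.
\end{proof}

\begin{thm}\label{primes}
Let $\kappa$ be a closure point, $|I| = \kappa$, and $h : \partial_I \to N$ admissible. There is $P \le N$ of size $\kappa$, containing the range of $h$, such that:
\begin{enumerate}
\item Every element of $P$ is isolated.
\item For every admissible $h' : \partial_I \to N'$ there is an embedding $F : P \to N'$ with $F \circ h = h'$.
\end{enumerate}
\end{thm}
\begin{proof}
Identify $\partial_I$ with its image under $h$, and write it as a union of small sets $Z_k$, $k < \omega$. We build an increasing chain of small sets $X_k$, each isolated by a small set $D_k$, such that $X_0 = \emptyset$ and $Z_k \subseteq X_{k+1} \le N$.Given $X_k$, choose a small $X \le N$ containing $X_k \cup Z_k$. Lemma \ref{density} gives $X'$ with the same type as $X$ over $D_k \cup Z_k$, isolated by some $D_{k+1} \supseteq D_k \cup Z_k$. Let $X'_k$ be the part of $X'$ corresponding to $X_k$. Since $D_k$ isolates $X_k$, we have $X'_k \equiv_{D_{k+1}} X_k$. Choose $X_{k+1}$ with $X_{k+1} X_k \equiv_{D_{k+1}} X' X'_k$.

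Let $P := \bigcup_k X_k$. Then (1) holds. For (2), note that $h$ and $h'$ give the same type to each small set, by (a) and (b). We build an increasing chain of maps $F_k : X_k \to N'$ such that $X_k D \equiv F_k(X_k) h'(D)$ for all small $D \subseteq \partial_I$. Given $F_k$, the extension property provides $F_{k+1} \supseteq F_k$ satisfying this for $D = D_{k+1}$. For a small $D \supseteq D_{k+1}$, choose $X''$ in $N$ with $X'' D \equiv F_{k+1}(X_{k+1}) h'(D)$. By isolation $X'' \equiv_D X_{k+1}$, so the condition holds for $D$ too. Let $F := \bigcup_k F_k$.
\end{proof}

\section{The pregeometry}\label{geom-sec}

\subsection{A minimal type}

From now on $g$ denotes the cardinal $g(\LS(K))$ of the trivial scheme. Fix an amalgamation cardinal $\nu_0 \ge 2^g + t(g)$, and put $\nu_1 := t(\nu_0)$. Fix a $g^+$-saturated dense order $I_0$ of size $\nu_0$ without endpoints, and put $N_0 := E(I_0)$. By Fact \ref{stable-facts} and categoricity, there is a minimal type $p$ over $N_0$.

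Let $K^*$ be the class of models in $K_{\ge \nu_1}$, expanded by constants for a tuple of the same type as $N_0$. This is an AEC with $\LS(K^*) = \nu_1$. We identify the constants with $N_0$. For $M \in K^*$, let $p(M)$ be the set of realizations of $p$ in $M$. We call these realizations \emph{points}.

The type $p$ is realized in $E(I_0 + \nu_0^+)$, say by $\tau(\by, \bz)$ with $\by$ in $I_0$ and $\bz$ above $I_0$. If $\bz_0 < \bz_1 < \cdots$ lie above an order $I \supseteq I_0$, we call the sequence of points $\tau(\by, \bz_k)$ \emph{standard} over $E(I)$. By Remark \ref{shift}, its $k$th term lies outside $E(I + \bz_0 + \cdots + \bz_{k-1})$.

\begin{lem}\label{kstar} \
\begin{enumerate}
\item $K^*$ is categorical in all large cardinals. Every large model of $K$ has an expansion in $K^*$.
\item If $M \le N$ are large models in $K^*$, then $|p(M)| = \|M\|$. If also $p(M) = p(N)$, then $M = N$.
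\item If $\nu \ge \nu_1$ is an amalgamation cardinal, then $p$ has exactly one nonalgebraic extension to each $M \in K^*_\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By the back and forth argument of Section \ref{types-sec}, $K^*$ is categorical in each $\kappa > \nu_1$ of cofinality $\omega$ that is closed under $t$. Apply Fact \ref{ecc}. The second assertion follows from the categoricity of $K$.

(2) For large $\lambda$, the model of size $\lambda$ is $E(I_0 + \lambda)$, which has $\lambda$ points. Suppose $M < N$ have the same points. Shrinking $N$, we may assume that both have size $\lambda$. By (1), we can repeat this extension $\lambda^+$ times, taking unions at limits. The result is a model of size $\lambda^+$ with only $\lambda$ points.

(3) A large extension of $M$ has a new point, by (2). Two nonalgebraic extensions of $p$ to $M$ agree over each $M' \le M$ of size $\nu_0$ containing $N_0$, by minimality. So they are equal, by Lemma \ref{locality} for the trivial scheme.
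\end{proof}

Let $Z$ be either a model in $K^*$ whose size $\nu$ is an amalgamation cardinal, or $N_0$, in which case we set $\nu := \nu_1$. Let $N \ge Z$ be in $K^*_{>\nu}$. For finite $A \subseteq p(N)$, define
\[
\cl_Z(A) := \bigcap \{ p(M) : M \in K^*,\ Z \cup A \subseteq M \le N \}.
\]
For infinite $A$, take the union over the finite subsets. It is enough to use models $M$ of size $\nu$. So by the extension property, whether $c \in \cl_Z(A)$ depends only on the $\equiv_\nu$-class of $ZAc$. In particular it does not change when $N$ is enlarged, and we enlarge $N$ whenever necessary. We write $\cl$ for $\cl_{N_0}$.

\begin{lem}\label{pregeom}
The operator $\cl_Z$ is a pregeometry, in which $p(M)$ is closed whenever $M \ge Z$ is in $K^*$. If $\ba, \bb$ are finite $\cl_Z$-independent tuples of the same length, then $Z\ba \equiv_\nu Z\bb$.
\end{lem}
\begin{proof}
It is immediate that $\cl_Z$ is a closure operator of finite character and that each $p(M)$ is closed.

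Suppose $A, A'$ are finite, $ZA \equiv_\nu ZA'$, $c \notin \cl_Z(A)$, and $c' \notin \cl_Z(A')$. We claim that $ZAc \equiv_\nu ZA'c'$. Choose models of size $\nu$ witnessing the last two conditions. Amalgamate them over $Z$, identifying $A$ with $A'$. By Lemma \ref{kstar}(3), a point outside the amalgam realizes both the type of $c$ over the first model and the type of $c'$ over the second. This proves the claim, and the last assertion of the lemma follows by induction.

If exchange fails, there are a finite $A$ and points $b \notin \cl_Z(A)$ and $c \notin \cl_Z(Ab)$ with $b \in \cl_Z(Ac)$. Choose points $b_i$, $i \le \nu^+$, each outside a model that contains $ZA$ and the earlier ones. By the claim, $b_i \in \cl_Z(A b_{\nu^+})$ for every $i < \nu^+$. But this closure has size at most $\nu$.
\end{proof}

\subsection{Adding one point}

Our next goal is Theorem \ref{dim-one}, which says that at a closure point a model can be extended by exactly one dimension of $\cl$.

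Call a finite tuple of points \emph{generic over} $M \in K^*$ if it is $\cl_Z$-independent for every $Z \le M$ in $K^*_{\nu_1}$. Standard tuples over $E(I)$ are generic over it. Suppose $\|M\|$ is an amalgamation cardinal. By Lemmas \ref{pregeom} and \ref{locality}, all generic $n$-tuples have the same Galois type over $M$. A $\cl_M$-independent tuple is clearly generic, so in this case the two notions coincide.

\begin{lem}\label{marked-scheme}
For each $n$ there is a scheme in which $\partial_I$ consists of a model in $K^*$ and $n$ points, a copy being admissible when the points are generic over the model.
\end{lem}
\begin{proof}
Let $L(I)$ be the sum of copies of $I_0$ indexed by $\nu_1 + I$, the first copy being $I_0$ itself. Let $N_I := E(L(I) + \omega)$. Let $\partial_I$ consist of $E(L(I))$ and a standard $n$-tuple over it. Condition (a) is clear, (b) was just observed, and (d) follows from Lemma \ref{kstar}(1).

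For (c), let $I = \bigcup_s I_s$ have suitable size, and let $\ba$ be generic over each $E(L(I_s))$. By the extension property, we may assume that $\ba$ lies in some $E(L(I) + J)$. Compare $\ba$ with a standard tuple. The finitely many indices from $L(I)$ that occur in the two tuples belong to some $L(I_s)$. This order is a sum of $g^+$-saturated orders, and both tuples are generic over $E(L(I_s))$. By Remark \ref{pattern} for the trivial scheme, they have the same type over $E(L(I))$.
\end{proof}

Call $\kappa$ \emph{good} if it is a closure point of all these schemes and is above $\nu_1$ and the thresholds of Lemma \ref{kstar}. Let $\kappa$ be good, $M \in K^*_\kappa$, and $\ba$ generic over $M$. We write $M[\ba]$ for a model given by Theorem \ref{primes}. Every model containing $M\ba$ contains such an $M[\ba]$.

A \emph{construction} is a continuous chain $\seq{M_i : i \le \gamma}$ in $K^*_\kappa$ such that $M_{i+1} = M_i[b_i]$ for points $b_i \notin M_i$. By Lemma \ref{kstar}(2), every extension of $M$ of size $\kappa$ is the end of a construction starting at $M$. By primeness, it then embeds over $M$ into any extension of $M$ of size $\kappa^+$. Thus \emph{good cardinals are amalgamation cardinals}, and $\cl_M$ is defined.

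\begin{lem}\label{construction}
Let $\kappa$ be good. For every construction as above,
\[
p(M_\gamma) = \cl_{M_0}(\{b_i : i < \gamma\}).
\]
\end{lem}
\begin{proof}
We first show that $p(M[\ba]) = \cl_M(\ba)$ for finite generic $\ba$. Otherwise $\ba c$ is $\cl_M$-independent for some $c \in p(M[\ba])$. This $c$ is isolated by $D \ba$ for some small $D \subseteq M$. Choose a small $Z \le M$ in $K^*$ which contains $D$ and whose size is an amalgamation cardinal above $t(|D| + \aleph_0)$. Choose $c' \in p(M) \setminus Z$. Both $\ba c$ and $\ba c'$ are $\cl_Z$-independent, so $c \equiv_{D \ba} c'$. By isolation, $c$ and $c'$ have the same type over $c'$, which is absurd.

We now prove the lemma by induction on $\gamma$. The zero and limit cases are immediate. Let $\gamma$ be a successor. There are $P \ge M_0$ and a $\cl_{M_0}$-independent sequence $\seq{c_i : i < \gamma}$ that spans $p(P)$. For finite $\gamma$, take $P = M_0[\bar c]$. For infinite $\gamma$, take $P = M_{\gamma - 1}$, and list the points $b_i$, $i < \gamma - 1$, in order type $\gamma$.

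Build increasing embeddings $M_i \to P$ over $M_0$ that send $b_j$ to $c_j$ for $j < i$. For $i < \gamma$, the induction hypothesis shows that $c_i$ is outside the image of $M_i$, so primeness lets us continue. Thus $M_\gamma$ embeds into $P$ with $b_i \mapsto c_i$, and the conclusion follows.
\end{proof}

It remains to replace the large base $M_0$ by the fixed base $N_0$.

\begin{thm}\label{dim-one}
Let $\kappa$ be good, $M \in K^*_\kappa$, and let $a \notin M$ be a point. Then $p(M[a]) = \cl(p(M) \cup \{a\})$.
\end{thm}
\begin{proof}
Let $c \in p(M[a])$. We may assume that $M = E(I_0 + J)$, where $J$ has no last element. By primeness we may also assume that $M[a] \le E(I_0 + J + \omega)$. Write $(a, c) = \bar\sigma(\by, \bz_0)$, with $\by$ in $I_0 + J$ and $\bz_0$ in $\omega$. Choose $\bz_0 < \bz_1 < \cdots$ in $\omega$, and put $(a_k, c_k) := \bar\sigma(\by, \bz_k)$.

Insert a new order $L$ of size $\kappa$, and set
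\[
M' := E(I_0 + L), \qquad M'' := E(I_0 + L + J).
\]
By Remark \ref{shift}, $a \notin M''$. By Lemma \ref{construction}, $c \in \cl_M(a)$, so $c \in M''[a]$. Now $M''[a]$ is the end of a construction starting at $M'$. By Lemma \ref{construction} again, $c \in \cl_{M'}(\bb a)$ for some finite $\bb$ in $p(M'')$. Shifting $\bz_0$ fixes $M''$, so $c_k \in \cl_{M'}(\bb a_k)$ for all $k$. Therefore, if $n$ exceeds the length of $\bb$, the tuple $w := (a_k, c_k)_{k < n}$ is not $\cl_{M'}$-independent.

We claim that $w$ is not $\cl$-independent either. If it were, it would have the same type over $E(I_0)$ as a standard $2n$-tuple with new indices in $\omega$. By Remark \ref{pattern}, the two tuples would have the same type over $E(I_0 + L) = M'$. But the standard tuple is $\cl_{M'}$-independent.

Each $a_k$ lies outside a model containing the earlier pairs, by Remark \ref{shift}. So there is $k$ with $c_k \in \cl(a_0 c_0 \ldots a_{k-1} c_{k-1} a_k)$. Move $\bz_0, \ldots, \bz_{k-1}$ into $J$, above $\by$, and move $\bz_k$ to $\bz_0$. This shows that $c \in \cl(p(M) \cup \{a\})$.
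\end{proof}

From now on, independence and dimension refer to $\cl$. A \emph{basis of $N$ over $M$} is a basis of $p(N)$ over $p(M)$, and $\dim(N/M)$ is its size. For large models, $\|N\| = \|M\| + \dim(N/M)$. The extension is \emph{simple} if $\dim(N/M) = 1$, and \emph{full} if $\dim(N/M) = \|M\|$.

\begin{cor}\label{bases-kappa}
Let $\kappa$ be good, $M \in K^*_\kappa$, and let $N, N'$ be extensions of $M$ of size $\kappa$. Any bijection between bases of $N$ and $N'$ over $M$ extends to an isomorphism $N \cong N'$ over $M$.
\end{cor}
\begin{proof}
Enumerate the first basis as $\seq{b_i : i < \gamma}$, and carry out a construction inside $N$ with these points. This is possible because, by Theorem \ref{dim-one}, $p(M_i)$ is spanned over $p(M)$ by the earlier points. For the same reason, primeness lets us extend the given bijection to each $M_i$ in turn. By Lemma \ref{kstar}(2), $M_\gamma = N$ and the resulting embedding is onto.
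\end{proof}

\section{Cubes and the transfer of amalgamation}\label{cubes-sec}

All models in this section are in $K^*_{>\nu_1}$. We identify $n \ge 1$ with $\{0, \ldots, n-1\}$.

\begin{defin}
An \emph{$n$-corner in $N$} consists of an increasing family $(M_u)_{u \subsetneq n}$ of strong submodels of $N$ and points $a_0, \ldots, a_{n-1}$ of $N$, independent over $p(M_\emptyset)$, such that $\{a_i : i \in u\}$ is a basis of $M_u$ over $M_\emptyset$ for each $u$. Its \emph{size} is $\|M_\emptyset\|$.

A \emph{top} for the corner is a model $M_n \le N$ which contains it and has basis $\ba$ over $M_\emptyset$. A corner with a top is an \emph{$n$-cube}. An \emph{isomorphism of corners} is a commuting family of isomorphisms $M_u \cong M'_u$, compatible with the assignment $a_i \mapsto a'_i$, together with that assignment.
\end{defin}

Thus a $1$-corner is a model with a point outside it. We consider the following statements about a cardinal $\lambda$.

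\begin{itemize}
\item[$(\mathrm{E}_n)$] There is an $n$-cube of size $\lambda$.
\item[$(\mathrm{P}_n)$] Every $n$-corner of size $\lambda$ in a model $N$ has a top in $N$.
\item[$(\mathrm{U}_n)$] Every isomorphism between the corners of two $n$-cubes of size $\lambda$ extends to an isomorphism of their tops.
\item[$(\mathrm{A}_n)$] Every isomorphism between $n$-corners in models $N$, $N'$, all of size $\lambda$, extends to an embedding of $N$ into an extension of $N'$.
\end{itemize}

\begin{thm}\label{cubes}
For each $n \ge 1$, the statements $(\mathrm{E}_n)$, $(\mathrm{U}_n)$, $(\mathrm{A}_n)$ hold in all large cardinals, and $(\mathrm{P}_n)$ holds at the members of cofinality $\omega$ of a closed unbounded class. Moreover, any two full extensions of a large model are isomorphic over it.
\end{thm}

The proof is by induction on $n$, using two lemmas. The first passes from closure points to all large cardinals.

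\begin{lem}\label{transfer}
Suppose $(\mathrm{E}_n)$, $(\mathrm{P}_n)$, $(\mathrm{U}_n)$ hold simultaneously at unboundedly many good cardinals. Then $(\mathrm{E}_n)$, $(\mathrm{U}_n)$, $(\mathrm{A}_n)$ hold in all large cardinals. If $n = 1$, then also any two full extensions of a large model are isomorphic over it.
\end{lem}
\begin{proof}
Consider three classes of diagrams.
\begin{enumerate}
\item The $n$-cubes.
\item The pairs of $n$-cubes that have the same corner.
\item The tuples $(\partial, N, N', f, f')$, where $\partial = ((M_u)_{u \subsetneq n}, \ba)$ is embedded as a corner in both $N$ and $N'$, the map $f$ is a bijection from $M_\emptyset$ onto a basis of $p(N)$ over $p(M_\emptyset) \cup \ba$, and $f'$ is such a map for $N'$.
\end{enumerate}
We regard a diagram as a structure with one sort for each model, constants for the $a_i$, and function symbols for the embeddings and for $f, f'$. A substructure in the class is strong if it is strong in each sort.

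Each class is an AEC. Coherence is inherited from $K^*$. Since $\cl$ has finite character and does not depend on the ambient model, independence and spanning are preserved under unions of chains. For the L\"owenheim-Skolem-Tarski axiom, close a set in $\omega$ steps under the functions, under passage to strong submodels, and under adding a finite set witnessing each instance of spanning. When a witness is $f(x)$ or $f'(x)$, add $x$ as well.

The size of a diagram is $\|M_\emptyset\|$. Class (1) has arbitrarily large members, so it has members of all large sizes. This is $(\mathrm{E}_n)$.

Let $\kappa$ be one of the given good cardinals. If $n > 1$, we use the lemma only when Theorem \ref{cubes} is known below $n$, and we assume this here. Then any two $n$-corners of the same large size are isomorphic: match the bases by categoricity, and extend one face at a time by $(\mathrm{U}_m)$, $m < n$. So for large $\kappa$, class (2) is categorical in $\kappa$ by $(\mathrm{U}_n)$.

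Class (3) is also categorical in $\kappa$. Given two members, choose an isomorphism $h$ of their corners. By $(\mathrm{P}_n)$ and $(\mathrm{U}_n)$, extend it to tops chosen inside the two models named $N$. The ranges of the two maps named $f$ are bases over these tops. Corollary \ref{bases-kappa} extends $h$ to the models $N$ in such a way that $f(x)$ goes to $f(h(x))$. Do the same for $N'$.

By Fact \ref{ecc}, classes (2) and (3) are categorical in every large $\lambda$. Each has a member of size $\lambda$ whose two halves are identical. Hence in \emph{every} member of size $\lambda$, the two halves are isomorphic over the corner. For class (2), this is $(\mathrm{U}_n)$. For $(\mathrm{A}_n)$, enlarge $N$ and $N'$ to full extensions of $M_\emptyset$, choose $f$ and $f'$, and use class (3). When $n = 1$, any two full extensions of $M_\emptyset$ can be expanded to a member of class (3), which gives the last assertion.
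\end{proof}

The second lemma provides condition (b) for the next dimension.

\begin{lem}\label{wd-cubes}
Let $n = m + 1 \ge 2$. Suppose that Theorem \ref{cubes} holds up to $m$, and that $(\mathrm{E}_n)$ holds in all large cardinals. Then $(\mathrm{A}_n)$ holds in unboundedly many cardinals.
\end{lem}
\begin{proof}
An $n$-cube has a lower face $(M_u)_{u \subseteq m}$ and an upper face $(M_{u \cup \{m\}})_{u \subseteq m}$, both of which are $m$-cubes. We call the upper face a simple extension of the lower one. Since $m$-cubes of the same large size are isomorphic, each of them has a simple extension.

Let $\theta$ be large, let $\rho$ be as in Fact \ref{wd}, and suppose that $(\mathrm{A}_n)$ fails throughout $[\theta, \rho)$. We build a continuous chain of diagrams $\partial^i$, $i \le \rho$, and a continuous tree of models $P_s$, $s \in {}^{\le \rho} 2$, with commuting embeddings. For $s$ of length $i$, the pair $(\partial^i, P_s)$ will be an $m$-cube of size $\theta + |i|$ with corner $\partial^i$. At limits we take direct limits.

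Consider stage $i$, and let $\nu := \theta + |i|$. By $(\mathrm{U}_m)$, we may identify each $P_s$, $s \in {}^i 2$, over $\partial^i$ with a single model $P$. Let $(\partial', P')$ be a simple extension of $(\partial^i, P)$. Then $P$ and $\partial'$ form an $n$-corner. All $n$-corners of size $\nu$ are isomorphic, and $(\mathrm{A}_n)$ fails at $\nu$. So this diagram embeds as a corner into models $N^0, N^1$ of size $\nu$ that cannot be amalgamated over it.

Extend $(\partial', P')$ by a continuous chain of $\nu$ simple extensions, and call the result $(\partial^{i+1}, P'')$. Then $P''$ is a full extension of $P'$. For $\ell = 0, 1$, the diagram $\partial'$ is an $m$-corner in $N^\ell$. By $(\mathrm{A}_m)$, $N^\ell$ embeds over $\partial'$ into an extension of $P'$, which we may take to be full. By uniqueness of full extensions, there is $e_\ell : N^\ell \to P''$ over $\partial'$. Let $P_{s\ell} := P''$, with the composite
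\[
P_s \cong P \longrightarrow N^\ell \xrightarrow{\ e_\ell\ } P''
\]
as the connecting map. This finishes the construction.

By $(\mathrm{U}_m)$ at $\rho$, there are isomorphisms $F_\eta : P_\eta \to P^*$ over $\partial^\rho$, for $\eta \in {}^\rho 2$, with a common target. Fact \ref{wd} gives $s$, $\eta \supseteq s0$, and $\eta' \supseteq s1$ such that $F_\eta$ and $F_{\eta'}$ agree on $P_s$. They also agree on $\partial'$. Hence they amalgamate the models $N^0$ and $N^1$ used at $s$ over the $n$-corner, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubes}]
Let $n = 1$. At a good cardinal, $M[a]$ is a top by Theorem \ref{dim-one}. It embeds into any other top, and the embedding is onto by Lemma \ref{kstar}(2). So Lemma \ref{transfer} applies. In particular $K$ has amalgamation in all large cardinals, by $(\mathrm{A}_1)$ and Lemma \ref{kstar}.

Let $n \ge 2$, and assume the theorem below $n$. Let $\kappa$ be a good cardinal satisfying $(\mathrm{P}_m)$ for all $m < n$. Choose $M_\emptyset \le M_n$ of size $\kappa$ with $\dim(M_n/M_\emptyset) = n$, and a basis $\ba$. Choose the remaining $M_u$ inside $M_n$ by $(\mathrm{P}_{|u|})$, in order of increasing $|u|$. This gives an $n$-cube. Thus the AEC of $n$-cubes has arbitrarily large members, and $(\mathrm{E}_n)$ holds in all large cardinals.

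Take a blueprint for that AEC. Let $N_I$ be the top of its value at $I$, and let $\partial_I$ be the corner. Call a copy admissible if it is an isomorphism onto a corner. This is a scheme. Conditions (a) and (c) follow from the finite character of $\cl$. Condition (b) is Lemma \ref{wd-cubes}. Condition (d) follows from categoricity and $(\mathrm{U}_m)$, $m < n$.

Let $\kappa$ be a large good closure point of this scheme. Given an $n$-corner of size $\kappa$ in $N$, let $P \le N$ be as in Theorem \ref{primes}. The corner is isomorphic to the corner of a cube, so $P$ embeds over it into a top. Hence $p(P)$ is spanned by $\ba$ over $p(M_\emptyset)$, and $P$ is itself a top. Any isomorphism onto the corner of a cube extends to an embedding of $P$ into the top of that cube, and this embedding is onto by Lemma \ref{kstar}(2). This proves $(\mathrm{P}_n)$ and $(\mathrm{U}_n)$ at $\kappa$. Now apply Lemma \ref{transfer}.
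\end{proof}

\begin{cor}\label{all-cubes}
There is $\kappa$ such that $(\mathrm{E}_n)$, $(\mathrm{P}_n)$, $(\mathrm{U}_n)$, $(\mathrm{A}_n)$ hold for all $n \ge 1$ in all $\lambda \ge \kappa$.
\end{cor}
\begin{proof}
Choose a good $\kappa$ which is above the countably many thresholds of Theorem \ref{cubes} and satisfies every $(\mathrm{P}_n)$. We prove $(\mathrm{P}_n)$ at $\lambda > \kappa$ by induction on $\lambda$, for all $n$ at once.

Let $((M_u)_{u \subsetneq n}, \ba)$ be a corner of size $\lambda$ in $N$, and write $M_n := N$. Closing off in $\omega$ steps, choose $M^0_u \le M_u$, $u \subsetneq n$, forming with $\ba$ a corner of size $\kappa$. Let $M^0_n \le N$ be a top for it. Let $\seq{d_i : i < \lambda}$ be a basis of $M_\emptyset$ over $M^0_\emptyset$.

We build continuous chains $M^i_u \le M_u$, increasing also in $u \subseteq n$, such that $\{a_k : k \in u\} \cup \{d_j : j < i\}$ is a basis of $M^i_u$ over $M^0_\emptyset$. At a successor step, proceed by induction on $|u|$. The models $M^i_v$ for $v \subseteq u$ and $M^{i+1}_v$ for $v \subsetneq u$, with the points $a_k$, $k \in u$, and $d_i$, form a $(|u|+1)$-corner in $M_u$ of size less than $\lambda$. Let $M^{i+1}_u$ be a top for it.

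By Lemma \ref{kstar}(2), $M^\lambda_u = M_u$ for $u \subsetneq n$. So $M^\lambda_n$ is the required top.
\end{proof}

\section{The main theorems}\label{main-sec}

A proper extension is \emph{minimal} if there is no strong submodel strictly between the two models.

\begin{thm}\label{main-thm}
Let $K$ be an AEC categorical in unboundedly many cardinals. There is $\kappa$ such that the following hold in $K_{\ge \kappa}$.
\begin{enumerate}
\item Amalgamation, joint embedding, and no maximal models.
\item Every extension $N$ of $M$ is the end of a continuous chain of minimal extensions starting at $M$. The cardinality of the set of steps does not depend on the chain, and it determines $N$ up to isomorphism over $M$.
\item There is a relation $M_1 \nf{M} M_2$, defined for $M \le M_1, M_2 \le N$, which is invariant under embeddings of $N$ and has the following properties.
\begin{enumerate}
\item \emph{Symmetry}, and \emph{monotonicity} in $M_1$ and $M_2$.
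\item \emph{Transitivity}: if $M_1 \nf{M} M_2$, $M_1 \le R$, and $R \nf{M_2} M_3$, then $M_1 \nf{M} M_3$.
\item \emph{Existence and uniqueness}: any two extensions of $M$ have an independent amalgam. Any two independent amalgams embed into a common model by maps that agree on both extensions.
\item \emph{Disjointness}: $M_1 \nf{M} M_2$ implies $M_1 \cap M_2 = M$.
\item \emph{Continuity}: the union of an increasing chain of independent triples is independent.
\item \emph{Local character}: if $M \le N$ and $A \subseteq N$, there are $M_0 \le M$ and $R \le N$ of size at most $|A| + \kappa$ with $A \subseteq R$ and $R \nf{M_0} M$.
\item \emph{Superstability}: if $\seq{M_i : i \le \delta}$ is increasing and continuous, $\delta$ is a limit, $M_\delta \le N$, and $A \subseteq N$ is finite, there are $i < \delta$ and $R \le N$ with $A \subseteq R$ and $R \nf{M_i} M_\delta$.
\end{enumerate}
\item For every $\theta \ge \kappa$, Galois types of length at most $\theta$ over a model are determined by their restrictions to submodels of size at most $\theta$. In particular, $K_{\ge\kappa}$ is $\kappa$-tame.
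\end{enumerate}
\end{thm}
\begin{proof}
By Fact \ref{ecc}, the previous sections apply to $K$. Let $\kappa$ be as in Corollary \ref{all-cubes}. When working over a base model, we expand it to a member of $K^*$. This also expands all its extensions.

\emph{Step 1: bases.} Let $B$ be a basis of $N$ over $M$. By $(\mathrm{P}_1)$ and Lemma \ref{kstar}(2), $N$ is the end of a continuous chain of simple extensions that add the members of $B$ one at a time. Suppose $N' \ge M$, and $h : B \to p(N')$ is an injection whose range is independent over $p(M)$. Using $(\mathrm{P}_1)$ and $(\mathrm{U}_1)$ along the chain, we extend $h$ to an embedding $N \to N'$ over $M$. It is onto if $h[B]$ is a basis. An extension is simple if and only if it is minimal, by $(\mathrm{P}_1)$ and Lemma \ref{kstar}(2). This proves (2).

Define $M_1 \nf{M} M_2$ to mean that $p(M_1)$ and $p(M_2)$ are independent over $p(M)$. Given two extensions of $M$, map their bases to disjoint parts of a basis of a sufficiently large extension. This gives an independent amalgam, so we have existence and amalgamation. The rest of (1) follows from categoricity. Properties (a), (b), and (e) hold in any pregeometry. Property (f) follows from finite character, by closing off in $\omega$ steps.

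\emph{Step 2: uniqueness.} Let $M_1 \nf{M} M_2$ in $N$. We claim that there is $R \le N$ containing $M_1 \cup M_2$ with
\begin{equation}\label{top}
p(R) = \cl(p(M_1) \cup p(M_2)),
\end{equation}
which embeds over $M_1$ and $M_2$ into any other independent amalgam.

Choose continuous chains of simple extensions $\seq{R_{i,0} : i \le \alpha}$ from $M$ to $M_1$, and $\seq{R_{0,j} : j \le \beta}$ from $M$ to $M_2$. Fill in a grid of models $R_{i,j} \le N$, continuous in each variable, with $p(R_{i,j}) = \cl(p(R_{i,0}) \cup p(R_{0,j}))$. By independence, the models $R_{i,j}$, $R_{i+1,j}$, $R_{i,j+1}$ and the two new basis points form a $2$-corner. So $(\mathrm{P}_2)$ provides $R_{i+1,j+1}$. Put $R := R_{\alpha,\beta}$. The same can be done in another independent amalgam, and $(\mathrm{U}_2)$ gives an isomorphism of the two grids, one cell at a time. This proves the claim. Uniqueness follows by amalgamating over $R$.

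\emph{Step 3: superstability.} Let $B$ be a basis of $N$ over $M_\delta$. Build a continuous chain of models $R_i \le N$ such that $B$ is a basis of $R_i$ over $M_i$. For $R_0$, use $(\mathrm{P}_1)$ repeatedly. For $R_{i+1}$, apply (\ref{top}) to $R_i \nf{M_i} M_{i+1}$. By Lemma \ref{kstar}(2), $R_\delta = N$. So some $R_i$ with $i < \delta$ contains $A$, and $R_i \nf{M_i} M_\delta$.

\emph{Step 4: disjointness and invariance.} Write $M = E(I)$, where $I = I_0 + J$ has no last element. By Step 1, we may assume that $M_1 \le E(I + L)$ for some $L$. Let $L'$ be a second copy of $L$, and let $\sigma : E(I + L) \to E(I + L + L')$ be induced by shifting $L$ to $L'$. By Remark \ref{shift}, $\sigma$ moves every element outside $M$. Place $M_2$ independently from $E(I + L + L')$ over $M$. By uniqueness, $(\sigma \rest M_1) \cup \mathrm{id}_{M_2}$ extends to an embedding. So $M_1 \cap M_2 = M$ in this independent amalgam, and therefore in all of them.

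We can now check that the relation does not depend on the expansion to $K^*$. We claim that $M_1 \nf{M} M_2$ if and only if there are continuous chains $\seq{M^i : i \le \alpha}$ and $\seq{R^i : i \le \alpha}$ in $N$ such that:
\begin{itemize}
\item The first is a chain of minimal extensions from $M$ to $M_1$.
\item $R^0 = M_2$, $M^i \le R^i$, and $M^{i+1} \cap R^i = M^i$.
\end{itemize}
If the triple is independent, use the first and last rows of the grid in Step 2, together with disjointness. Conversely, given such chains, choose $a_i \in p(M^{i+1}) \setminus M^i$. These points form a basis of $M_1$ over $M$. Since $a_i \notin R^i$, they are independent over $p(M_2)$. The displayed conditions do not mention $p$, so (3) is proved.

\emph{Step 5: tameness.} Let $x, x'$ be tuples of length at most $\theta$ in $N \ge M$, with the same Galois type over every submodel of $M$ of size at most $\theta$. By (f), choose $M_0$ and $R$ of size at most $\theta$ such that $R$ contains $xx'$ and $R \nf{M_0} M$. There are $R' \ge R$ and $F : R \to R'$ over $M_0$ with $F(x) = x'$. By existence we may assume that $R' \nf{R} N$. Then $R' \nf{M_0} M$, by (a) and (b). By uniqueness, $F \cup \mathrm{id}_M$ extends to an embedding of $N$ into an extension of $N$. So $x$ and $x'$ have the same Galois type over $M$.
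\end{proof}

\begin{proof}[Proof of Theorems \ref{abstract-1} and \ref{abstract-2}]
An AEC is determined by its models of size at most $\LS(K)$ and the strong inclusions between them. So, up to renaming of the vocabulary, there is only a set of AECs with $\LS(K) \le \lambda$. Choose $\mu$ above the threshold of Fact \ref{ecc}, and above the cardinal $\kappa$ of Theorem \ref{main-thm} for each of these classes to which that theorem applies.
\end{proof}

\section{Shortness does not follow}\label{example-sec}

An AEC is \emph{fully $(<\lambda)$-short} if tuples of any length have the same Galois type over a model whenever their corresponding subtuples of length less than $\lambda$ do. It is \emph{fully good} if it has an independence relation, defined for arbitrary sets over models, with the properties in \cite[Definition 8.1]{vasey-indep}. These include uniqueness, extension, symmetry, the witness property, superstable local character, and full model continuity. Question 15.2 of \cite{vasey-indep} asks whether every fully good AEC is fully tame and short.

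If there is a proper class of strongly compact cardinals, then every AEC is fully tame and short \cite{boney}. The next result shows that some large cardinal assumption is necessary, even for totally categorical classes. The use of homomorphisms into $\Z$ to obstruct locality goes back to \cite{baldwin-shelah, boney-unger}.

\begin{thm}\label{not-short}
There is a fully good AEC $K$ with $\LS(K) = \aleph_0$, categorical in every infinite cardinal, which is not fully $(<\lambda)$-short for any infinite $\lambda$ that lies below every measurable cardinal.
\end{thm}
\begin{proof}
A model consists of an infinite set $I$, sets $T$ and $U$ with surjections $T \to I$ and $U \to I^3$, actions of $\Z$ on $T$ and $U$ which are free and transitive on each fiber, and a map $\sigma : T^3 \to U$ over $I^3$ such that
\[
\sigma(x + k, y + l, z + m) = \sigma(x, y, z) + k + l - m.
\]
Order the class by substructure. Choosing one element in each fiber of $T$ determines the whole structure. Hence a bijection between the sets $I$ of two models, together with a $\Z$-equivariant bijection for each fiber of $T$, extends uniquely to an isomorphism. In particular, $K$ is an AEC categorical in every infinite cardinal.

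The submodels of a model correspond to the infinite subsets of $I$. Each element has a support in $I$, of size at most three. Declare $A$ and $B$ independent over $M$ if $\supp(A) \cap \supp(B) \subseteq I^M$. Existence and extension follow by moving indices to new ones. Uniqueness holds because isomorphisms prescribed on disjoint sets of indices can be combined. Stability and the remaining properties are immediate from the finiteness of supports. So $K$ is fully good.

Let $M$ be countable, and let $N \ge M$ have $I^N \setminus I^M = \Z^\lambda$. For $f \in \Z^\lambda$, choose $x_f \in T$ over $f$. Let $e_\alpha$, $\alpha < \lambda$, be the unit vectors, and let $\mathbf{1}$ be the constant function with value $1$. Let $\ba$ list the elements
\[
\sigma(x_f, x_h, x_{f+h}) \quad (f, h \in \Z^\lambda), \qquad x_{e_\alpha} \quad (\alpha < \lambda), \qquad x_{\mathbf{1}}.
\]
Let $\ba'$ be the same list with the last entry replaced by $x_{\mathbf{1}} + 1$.

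A subtuple of $\ba$ of length less than $\lambda$ omits some $x_{e_\alpha}$. The automorphism over $M$ given by $x_f \mapsto x_f + f(\alpha)$ sends it to the corresponding subtuple of $\ba'$.

Suppose that $\ba$ and $\ba'$ have the same Galois type over $M$. An embedding of $N$ that sends $\ba$ to $\ba'$ fixes each index $f$, so it sends $x_f$ to $x_f + \varphi(f)$ for some $\varphi(f) \in \Z$. The three kinds of entries show that $\varphi$ is additive, that $\varphi(e_\alpha) = 0$ for all $\alpha$, and that $\varphi(\mathbf{1}) = 1$. By a theorem of \L o\'s \cite[\S 94]{fuchs}, no such homomorphism $\Z^\lambda \to \Z$ exists when $\lambda$ is below every measurable cardinal.
\end{proof}

\end{document}
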